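\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\est}{\operatorname{est}}
\newcommand{\Canon}{\mathsf{Canon}}
\newcommand{\Ra}{\textsf{R1}\xspace}
\newcommand{\Rb}{\textsf{R2}\xspace}
\newcommand{\Rc}{\textsf{R3}\xspace}
\newcommand{\CellList}{\textsc{CellList}\xspace}
\newcommand{\LargeBlock}{\textsc{LargeBlock}\xspace}
\newcommand{\ExcBlock}{\textsc{ExcBlock}\xspace}
\newcommand{\Dom}{\textsc{Dom}\xspace}

\title{Finding Maxima and Dominance Pairs\\
with Half as Many Logarithmic Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

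\begin{document}
\maketitle

\begin{abstract}
We study dominance searching: Store a set $P$ of $n$ points in $\R^d$
so that the points smaller than a query point in every coordinate can
be found quickly. For any constants $d\geq 4$ and $\eps>0$, we give a
deterministic data structure that is built in
$O(n\log^{\lfloor d/2\rfloor-1+\eps}n)$ time and space and answers a
query in $O(\log^{\lfloor d/2\rfloor-1+\eps}n+k)$ time, where $k$ is
the number of reported points. Consequently, the maxima of $n$ points
in $\R^d$ can be computed in $O(n\log^{\lfloor d/2\rfloor-1+\eps}n)$
time. The worst-case bounds for this problem have grown by one
logarithmic factor per dimension since the algorithm of Kung, Luccio
and Preparata from 1975, and the best of them was $O(n\log^{d-3}n)$. We
improve it for every $d\geq 5$. On a pointer machine, the exponent
$\lfloor d/2\rfloor-1$ in our space bound is optimal for dominance
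reporting with polylogarithmic query overhead.
\end{abstract}

\section{Introduction}
Many problems on points and axis-parallel boxes come down to comparing
vectors coordinate by coordinate. A point $q\in\R^d$ \emph{dominates} a
point $p$ if $p_t<q_t$ for every $1\leq t\leq d$. The basic searching
problem for this relation is the following.
\begin{quote}
Store a set $P$ of $n$ points in $\R^d$ so that, for a query point $q$,
we can quickly decide whether $q$ dominates a point of $P$, or list all
points of $P$ that it dominates.
\end{quote}
In its offline versions, we ask for all dominance pairs in $P$, or for
the \emph{maxima} of $P$, that is, the points that no other point
dominates. For example, suppose that each of $n$ offers is rated under
$d$ criteria. The maxima, also called the skyline or the Pareto front,
are the offers that no competitor beats under all criteria. In such
applications the time for building the data structure matters as much
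as the query time.

The standard way to handle one more coordinate is to add one more level
of search trees, at the price of a logarithmic factor. Boxes get a
discount. Two boxes in $\R^d$ intersect if and only if $2d$
inequalities hold, so box intersection is a dominance problem in
$\R^{2d}$. Yet it needs only about $d$ logarithmic factors, because one
tree handles both ends of an interval. Structures of this kind underlie
the work of Oh and Ahn~\cite{OhAhn} on reporting the pairs of boxes
that intersect in a query box. In this paper we ask whether the
discount is due to the special form of boxes. We show that it is not:
every dominance problem can be solved with one logarithmic factor per
two coordinates.

\paragraph{Previous Work.}
Let $d\geq4$ be a constant. Kung, Luccio and Preparata~\cite{KLP}
computed the maxima in $O(n\log^{d-2}n)$ time. Their algorithm is a
standard example of multidimensional
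divide-and-conquer~\cite{Bentley}. Gabow, Bentley and
Tarjan~\cite{GBT} reduced the time to $O(n\log^{d-3}n\log\log n)$.
Chan, Larsen and P\u{a}tra\c{s}cu~\cite{CLP} obtained
$O(n\log^{d-3}n)$ expected time for maxima, and $O(n\log^{d-3}n+k)$
expected time for reporting all $k$ dominance pairs, on a word RAM.
Afshani, Chan and Tsakalidis~\cite{ACT} gave deterministic algorithms
with the same bounds. To our knowledge, no worst-case bound of the form
$n\log^{\alpha d+O(1)}n$ with $\alpha<1$ was known.

For online queries, Afshani~\cite{Afshani} achieved $O(n)$ space and
$O(\log n+k)$ query time in $\R^3$. Nekrich and Rahul~\cite{NR}
achieved $O(n\log n)$ space and $O(\log n\log\log n+k)$ query time in
$\R^4$. On a pointer machine, the smallest known structures with query
time $O(\log^{O(1)}n+k)$ have size
$O(n(\log n/\log\log n)^{d-3})$~\cite{AAL}. On a word RAM,
Nekrich~\cite{Nekrich} saves about one further logarithmic factor of
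space.

Chazelle~\cite{ChazelleLB} proved that reporting the points in a query
box in $\R^h$ in $O(\log^{O(1)}n+k)$ time on a pointer machine requires
$\Omega(n(\log n/\log\log n)^{h-1})$ space. The map $x\mapsto(x,-x)$
turns such a query into a dominance query in $\R^{2h}$. Thus the
exponent of the logarithm in the space needed for dominance reporting
was known to lie between $\lfloor d/2\rfloor-1$ and $d-3$.

\paragraph{Our Result.}
We show that the smaller exponent is the correct one, and that it can
be approached for the construction time and the query time as well. For
any constant $\eps>0$, our data structure is built in
$O(n\log^{\lfloor d/2\rfloor-1+\eps}n)$ time and space and has query
time $O(\log^{\lfloor d/2\rfloor-1+\eps}n+k)$
(Theorem~\ref{thm:main}). For maxima this gives the following running
times.
\begin{center}
\begin{tabular}{c|cccc}
 & $d=5$ & $d=6$ & $d=7$ & general $d$\\ \hline
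previous & $n\log^2n$ & $n\log^3n$ & $n\log^4n$ & $n\log^{d-3}n$\\
new & $n\log^{1+\eps}n$ & $n\log^{2+\eps}n$ & $n\log^{2+\eps}n$ &
$n\log^{\lfloor d/2\rfloor-1+\eps}n$
\end{tabular}
\end{center}
The same bounds, plus $O(k)$, hold for reporting all dominance pairs.
We also give applications to containment among boxes and to $L_1$
nearest neighbors. Box intersection already has the discount, so we do
not improve the bounds of~\cite{OhAhn}. Our algorithms are
deterministic. They use comparisons of input coordinates and arithmetic
on $O(\log n)$-bit integers, and they need no random access. The hidden
constants depend on $d$ and $\eps$ and are large.

The idea is as follows. We place $b$ nested grids on each axis, for a
large constant $b$, so that a point lies in about $b^d$ cells of
different shapes. A query that dominates many points is easy. The
points dominated by the other queries nearly form an antichain, and in
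an antichain the position on some axis is nearly determined by the
positions on the remaining axes. We use this to dispose of two axes
with only $O(b\log b)$ choices. Repeating the step, every input point
and every query point selects about $b^{\lfloor d/2\rfloor-1}$ of its
cells, each holding $n^{O(1/b)}$ input points. Apart from a few
exceptional input points, the two members of each remaining dominance
pair select a common cell. We then recurse in the selected cells.

Some ingredients are known. Grids of polynomial fan-out go back to
Bentley and Maurer~\cite{BM}. Charging a slow search to a large output
is Chazelle's filtering search~\cite{ChazelleFS}, and queries with
small output are treated separately in the work on shallow
cuttings~\cite{Afshani}. Lemma~\ref{lem:regular} uses counting versions
of the submodularity of entropy and of the projection inequality for
weak antichains of Engel et al.~\cite{EMPR}. The main new ingredient is
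the selection of cells in Section~\ref{sec:canon}.

\medskip
We write $[d]=\{1,\ldots,d\}$ for the set of axes. Vectors are compared
entry by entry, $\wedge$ and $\vee$ denote the entrywise minimum and
maximum, and $\one$ is the all-ones vector. We write
$c[t\leftarrow\ell]$ for the vector $c$ with its $t$th entry replaced
by $\ell$. A \emph{lowest} point of a set is one with the smallest
first coordinate. Logarithms without a base are binary.

If $d$ is even, we append a coordinate that is $0$ for input points and
$1$ for query points. This does not change $\lfloor d/2\rfloor$. Hence,
until Theorem~\ref{thm:main}, we assume that
\[
d=2g+3,\qquad\text{where } g=\lfloor d/2\rfloor-1\geq 1.
\]

\section{Shallow Case}\label{sec:shallow}
This section treats the dominance pairs $(p,q)$ in which $q$ dominates
few input points. We assign to such a pair a small cell containing both
points, so that each point is involved in few cells.

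Let $b\geq2$ be a constant power of two, to be chosen in
Section~\ref{sec:ds}. Constants hidden by the $O$-notation may depend
on $b$ from now on. We assume that $n\geq b^{db}$, and we set
\[
r=\lfloor n^{1/b}\rfloor+1,\qquad K=r^{d+1},\qquad \lambda=r^{2d+1}.
\]
Then $b^d\leq r\leq n^{2/b}$ and $n<r^b$. A point is \emph{shallow} if
it dominates at most $3K$ points of $P$.

\subsection{Configurations of Two Points}\label{sec:config}
On each axis, we replace the coordinates of the points of $P$ by their
ranks $0,\ldots,n-1$, breaking ties arbitrarily. We replace a query
coordinate by the number of input coordinates smaller than it. This
preserves dominance between query points and input points. All points
now lie in the grid $\{0,\ldots,r^b-1\}^d$, and we write each
coordinate with $b$ digits in base $r$.

A \emph{type} is a vector $c\in\{0,\ldots,b\}^d$, and its entries are
called \emph{levels}. For a grid point $x$, the \emph{cell} $C_x(c)$
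consists of the grid points whose $t$th coordinate has the same first
$c_t$ digits as $x_t$ for every $t$. The cells of one type partition
the grid. For a cell $C$, let $|C|$ be the number of points of $P$ in
it. The \emph{profile} of $x$ is the function
\[
E_x(c)=\log_\lambda|C_x(c)|,
\]
with value $-\infty$ for an empty cell. A profile is non-increasing and
is at most $b$.

Suppose that $q$ dominates $p$. The \emph{configuration} of $(p,q)$ is
the type $m$ in which $m_t$ is the length of the longest common prefix
of $p_t$ and $q_t$. It belongs to $M=\{0,\ldots,b-1\}^d$.

\begin{observation}\label{obs:config}
Let $q$ dominate $p$ with configuration $m$.
\begin{itemize}
\item[(a)] For every type $c\leq m$, we have $C_p(c)=C_q(c)$, and thus
$E_p(c)=E_q(c)$.
\item[(b)] Every coordinate value that shares its first $m_t+1$ digits
with $p_t$ is smaller than $q_t$.
\end{itemize}
\end{observation}

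\subsection{Regular Points}
Let $c$ be a type and let $Z$ be a proper subset of $[d]$. For
$p\in P$, consider the points of $P$ whose $c_t$-digit prefix on axis
$t$ equals that of $p$ for every $t\in Z$ and is smaller than that of
$p$ for every $t\notin Z$. We say that $p$ is \emph{$(c,Z)$-exposed} if
there are at most $3K$ such points.

\begin{definition}
A point $p\in P$ is \emph{regular} if the following conditions hold for
all types $c,c'$ and all proper subsets $Z$ of $[d]$.
\begin{itemize}
\item \Ra. If $c\leq c'\leq c+\one$, then $E_p(c)\leq E_p(c')+1$.
\item \Rb. $E_p(c)+E_p(c')\leq E_p(c\wedge c')+E_p(c\vee c')+1$.
\item \Rc. If $p$ is $(c,Z)$-exposed, then
$E_p(c[t\leftarrow0])\leq E_p(c)+1$ for some $t\notin Z$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:regular}
All but $O(n/r^d)$ points of $P$ are regular.
\end{lemma}
\begin{proof}
There are $O(1)$ choices of $c$, $c'$ and $Z$, so we fix them and count
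the points violating each condition.

A cell $C$ of type $c$ has at most $r^d$ subcells of type $c'$ when
$c\leq c'\leq c+\one$. A point of $C$ violating \Ra lies in a subcell
with fewer than $|C|/\lambda$ points. Hence at most $r^dn/\lambda$
points violate \Ra.

For \Rb, give each $p\in P$ the weight
\[
\frac{|C_p(c)|\,|C_p(c')|}{|C_p(c\wedge c')|\,|C_p(c\vee c')|}.
\]
Let $C$ be a nonempty cell of type $c\wedge c'$. Each nonempty subcell
of type $c\vee c'$ is the intersection of subcells $X$ and $X'$ of $C$
of types $c$ and $c'$, and its points have total weight
$|X|\,|X'|/|C|$. Summing over $X$ and $X'$, the weight in $C$ is at
most $|C|$. So the total weight is at most $n$. A point violating \Rb
has weight greater than $\lambda$, and thus there are at most
$n/\lambda$ such points.

For \Rc, group the points by their prefixes on the axes of $Z$. Within
one group, a cell of type $c$ is identified by the integer vector $z$
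of its prefixes on the other axes. For any integer vector $z$, let
$\phi(z)$ be the number of points of the group whose vector is smaller
than $z$ in every entry. The function $\phi$ is non-decreasing.

Consider a cell $z$ containing a $(c,Z)$-exposed point. Then
$\phi(z)\leq3K$ and $\phi(z+\one)>\phi(z)$. Add one to the entries of
$z$ in the order of the axes, and label the cell with the first axis
$t$ at which $\phi$ grows. Writing $\delta_t$ for the vector added
before axis $t$ and $e_t$ for the unit vector, we have
\[
\phi(z)=\phi(z+\delta_t)<\phi(z+\delta_t+e_t).
\]
Suppose that two cells $z$ and $z'$ with label $t$ differ only on axis
$t$, with $z_t<z'_t$. Then
\[
\phi(z')=\phi(z'+\delta_t)\geq\phi(z+\delta_t+e_t)>\phi(z).
\]
It follows that a cell $C$ of type $c[t\leftarrow0]$ contains at most
$3K+1$ cells with label $t$. If one of them contains a point violating
\Rc, it has fewer than $|C|/\lambda$ points. Summing over $C$ and $t$,
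at most $d(3K+1)n/\lambda=O(n/r^d)$ points violate \Rc.
\end{proof}

The next lemma is the only place in this section where we use the
assumption that $q$ is shallow. Its first part says that, after some
axes have been refined all the way to $m$, one of the other axes is
redundant.

\begin{lemma}\label{lem:redundant}
Let a shallow grid point $q$ dominate a regular point $p$ with
configuration $m$.
\begin{itemize}
\item[(a)] If $Z$ is a proper subset of $[d]$ and a type $c\leq m$
agrees with $m$ on $Z$, then $E_p(c[t\leftarrow0])\leq E_p(c)+2$ for
some $t\notin Z$.
\item[(b)] If a type $c\leq m$ agrees with $m$ on at least $d-1$ axes,
then $E_p(c)\leq4$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), let $c'$ be obtained from $c$ by adding one to the levels on
$Z$. By Observation~\ref{obs:config}(b), $q$ dominates every point
counted in the definition of being $(c',Z)$-exposed. So $p$ is
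$(c',Z)$-exposed. For the axis $t$ given by \Rc, we obtain from \Ra
that
\[
E_p(c[t\leftarrow0])\leq E_p(c'[t\leftarrow0])+1\leq E_p(c')+2
\leq E_p(c)+2.
\]
For (b), note that $q$ dominates all of $C_p(m+\one)$. This cell
therefore has at most $3K\leq\lambda$ points, and $E_p(m)\leq2$ by \Ra.
Part (a), applied to $m$ and $Z=[d]\setminus\{t\}$, gives
$E_p(m[t\leftarrow0])\leq4$ for every $t$. The claim follows because
$E_p$ is non-increasing.
\end{proof}

\subsection{Canonical Cell of a Dominance Pair}\label{sec:canon}
We define a procedure $\Canon(E,m)$ whose input is the profile $E$ of a
grid point and a vector $m\in M$. It either fails or returns a type.
The procedure maintains a \emph{base} type $a\leq m$ and a set $F$ of
\emph{active} axes. Initially $a=0$ and $F=[d]$. It performs $g$
ordinary rounds, each of which deactivates two axes, and then a final
round on the remaining three axes.

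\paragraph{The Walk.}
Every round uses an increasing sequence of types, which we call the
\emph{walk}. It starts at $a$. The \emph{direction} of a type $c$ on
the walk is the axis $t\in F$ minimizing $E(c[t\leftarrow a_t])$, with
ties broken by the smallest index. In other words, it is the active
axis whose refinement beyond the base is the most redundant. If
$c_t=b-1$, the walk ends. Otherwise, its next type is obtained by
adding one to $c_t$. The walk depends only on $E$, $a$ and $F$.

The \emph{exit} for $m$ is the last type $c$ of the walk with $c\leq m$.
Equivalently, a type $c$ of the walk with direction $i$ is the exit if
and only if
\begin{equation}\label{eq:exit}
c\leq m\quad\text{and}\quad c_i=m_i.
\end{equation}

\paragraph{Ordinary Rounds.}
Let $c$ be the exit, let $i$ be its direction, and let
$F'=F\setminus\{i\}$. We round the levels of $c$ on $F'$ upwards, as
coarsely as $m$ permits. A coarse rounding has few possible results. If
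only a fine rounding is possible, then $m$ is close to $c$ on a second
axis, and the level of $m$ on that axis has few possible values.

For $s\geq0$, let $c^{(s)}$ be the vector indexed by $F'$ that is
obtained by setting the $s$ least significant binary digits of each
$c_t$ to one. It is non-decreasing in both $c$ and $s$. Take the
largest $s$ such that $c^{(s)}\leq m$ on $F'$. Then
$0\leq s\leq\log b$. Put $x=c^{(s)}$ and $y=c^{(s+1)}$, and note that
$y$ is determined by $x$ and $s$. Let $j$ be the smallest axis of $F'$
with $m_j<y_j$. Let $u$ be the first type of the walk that has
direction $i$ and satisfies $u^{(s)}=x$. The new active set is
$F\setminus\{i,j\}$, and the new base $a'$ is given by
\[
a'_t=\begin{cases}
a_t & \text{if } t\notin F,\\
u_i & \text{if } t=i,\\
m_j & \text{if } t=j,\\
y_t & \text{if } t\in F' \text{ and } t<j,\\
x_t & \text{if } t\in F' \text{ and } t>j.
\end{cases}
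\]
We have $c[i\leftarrow a_i]\leq a'\leq m$. We call $(i,s,x,j,m_j)$ the
\emph{outcome} of the round.

\paragraph{The Final Round.}
We say that a type $c$ is \emph{light} if $E(c)\leq12d$. For any other
type, let $\rho(c)$ be the smallest integer power of $3/2$ that is at
least $E(c)$. Let $c$ be the exit and let $i$ be its direction. If $c$
is light, we return the first light type of the walk.

Otherwise, let $j<j'$ be the two other active axes and let
$\rho=\rho(c)$. Let $u$ be the first type of the walk that has
direction $i$ and satisfies $\rho(u)=\rho$. We do the following.
\begin{enumerate}
\item For each $t\in\{j,j'\}$, find the smallest level
$w_t\in[u_t,m_t]$ with $E(u[t\leftarrow w_t])\leq\rho/2$. Let $w$ be
the type with these two levels that agrees with $u$ on the other axes.
\item Find the smallest level $\ell\in[w_j,m_j]$ such that
$w[j\leftarrow\ell]$ is light, and return this type.
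\end{enumerate}
If one of these levels does not exist, the procedure fails. For any
level $\ell\leq c_t$ we have
$E(u[t\leftarrow\ell])\geq E(c)>2\rho/3$, since $u\leq c$. Thus,
whenever Step~1 succeeds,
\begin{equation}\label{eq:beyond}
w_j>c_j\quad\text{and}\quad w_{j'}>c_{j'}.
\end{equation}

A returned type is always light and at most $m$. Moreover, each walk is
needed only up to its exit, so the procedure evaluates $E$ only at
types that are at most $m$. Together with
Observation~\ref{obs:config}(a), this gives the following.

\begin{observation}\label{obs:local}
If $q$ dominates $p$ with configuration $m$, then $\Canon(E_p,m)$ and
$\Canon(E_q,m)$ both fail or both return the same type $c$. In the
latter case $C_p(c)=C_q(c)$, and this cell contains at most
$\lambda^{12d}$ points of $P$.
\end{observation}

We call this cell the \emph{canonical cell} of $(p,q)$. We first show
that it exists for the pairs we are interested in, and then bound the
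number of canonical cells of one point.

\begin{lemma}\label{lem:exist}
If a shallow grid point $q$ dominates a regular point $p$ with
configuration $m$, then $\Canon(E_p,m)$ does not fail.
\end{lemma}
\begin{proof}
Write $E=E_p$. All its values are finite. Consider a round with base
$a$ and active set $F$. For a type $v$, let $\bar v$ be the type that
agrees with $v$ on $F$ and with $m$ outside $F$. We prove by induction
that
\begin{equation}\label{eq:inv}
E(a)\leq E(\bar a)+\alpha,
\end{equation}
where $\alpha$ is four times the number of completed rounds. Initially
$\bar a=a$, so this holds.

Assume that \eqref{eq:inv} holds at the start of a round. If
$a\leq v\leq m$ and $v$ agrees with $a$ outside $F$, then
$v\wedge\bar a=a$ and $v\vee\bar a=\bar v$. For every such $v$,
condition \Rb yields
\begin{equation}\label{eq:bar}
E(v)\leq E(\bar v)+\alpha+1.
\end{equation}
Let $c$ be the exit and let $i$ be its direction. By
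Lemma~\ref{lem:redundant}(a) with $Z=[d]\setminus F$, there is an axis
$t\in F$ with $E(\bar c[t\leftarrow0])\leq E(\bar c)+2$. By the choice
of the direction and by \eqref{eq:bar},
\[
E(c[i\leftarrow a_i])\leq E(c[t\leftarrow a_t])
\leq E(\bar c[t\leftarrow a_t])+\alpha+1\leq E(\bar c)+\alpha+3.
\]
Now let $v$ be any type with $v\geq c[i\leftarrow a_i]$. Then also
$v\wedge\bar c\geq c[i\leftarrow a_i]$, so
$E(v\wedge\bar c)\leq E(\bar c)+\alpha+3$. Applying \Rb to $v$ and
$\bar c$, we get
\begin{equation}\label{eq:drop}
E(v)\leq E(v\vee\bar c)+\alpha+4
\qquad\text{for all } v\geq c[i\leftarrow a_i].
\end{equation}

In an ordinary round, we apply \eqref{eq:drop} to $v=a'$. The type
$a'\vee\bar c$ agrees with $a'$ on $F\setminus\{i,j\}$. It agrees with
$m$ on all other axes, because $c_i=m_i$ and $a'_j=m_j$. So we obtain
\eqref{eq:inv} for the next round.

In the final round, $\alpha=4g=2d-6$. We may assume that $c$ is not
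light, so that $\rho>12d$. Let $t\in\{j,j'\}$. The type
$c[t\leftarrow m_t]$ agrees with $m$ on two of the three active axes.
Hence $E(c[t\leftarrow m_t])\leq\alpha+5$ by \eqref{eq:bar} and
Lemma~\ref{lem:redundant}(b). We apply \Rb to $u[t\leftarrow m_t]$ and
$c$. Their minimum is at least $u$, and their maximum is
$c[t\leftarrow m_t]$. Since $E(u)\leq\rho$ and $E(c)>2\rho/3$,
\[
E(u[t\leftarrow m_t])\leq E(u)-E(c)+\alpha+6<\rho/3+2d<\rho/2.
\]
Thus Step~1 succeeds. By \eqref{eq:beyond}, we can apply
\eqref{eq:drop} to $v=w[j\leftarrow m_j]$. The type $v\vee\bar c$
agrees with $m$ on every axis except possibly $j'$. By
Lemma~\ref{lem:redundant}(b), we get $E(v)\leq\alpha+8\leq12d$. Thus
Step~2 succeeds as well.
\end{proof}

The following lemma needs no regularity, so it applies to query points
too. Let
\[
A=(2d^3\,b\log b)^g\cdot7\log b.
\]

\begin{lemma}\label{lem:few}
For any profile $E$, the calls $\Canon(E,m)$ with $m\in M$ return at
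most $A$ distinct types. For each returned type $z$, there is
$z^+\in M$ such that $\Canon(E,m)=z$ if and only if $z\leq m\leq z^+$.
\end{lemma}
\begin{proof}
We claim that the vectors $m$ producing a given sequence of outcomes of
ordinary rounds all lead to the same $a$ and $F$, and that they form a
product of intervals with smallest element $a$ whose interval on each
active axis $t$ is $[a_t,b-1]$. This is true before the first round.

Assume it before some round, so that the walk of this round is fixed.
Consider an outcome $(i,s,x,j,\ell)$ that occurs. It determines $y$,
$u$ and $a'$. The types of the walk with direction $i$ have the levels
$a_i,a_i+1,\ldots$ on axis $i$, in this order. Since $c^{(s)}$ is
non-decreasing along the walk, those with $c^{(s)}=x$ are consecutive
among them. Their levels on axis $i$ form an interval $I$ starting at
$u_i$. By \eqref{eq:exit} and $c\leq c^{(s)}$ on $F'$, a vector $m$ of
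the current product has this outcome if and only if
\[
m_i\in I,\qquad m_j=\ell,\qquad
m_t\geq y_t\ \ (t\in F',\,t<j),\qquad
m_t\geq x_t\ \ (t\in F',\,t>j).
\]
This proves the claim.

We count the outcomes of the round. There are at most $d^2$ choices of
$(i,j)$ and $\log b+1$ choices of $s$. Each entry of $c^{(s)}$ is
non-decreasing along the walk and takes at most $b/2^s$ values, so
there are at most $db/2^s$ choices of $x$. Finally
$x_j\leq\ell<y_j\leq x_j+2^s$, which leaves at most $2^s$ choices of
$\ell$. In total there are at most $2d^3b\log b$ outcomes.

Now consider the final round. The exit is light if and only if the walk
has a light type and $m$ is at least the first such type. These vectors
$m$ form a product of intervals whose smallest element is the returned
type.

In every other successful case, the pair $(i,\rho)$ determines $u$, $w$
and the returned type $z$. As $E$ is non-increasing along the walk, the
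non-light types $c$ of the walk with direction $i$ and $\rho(c)=\rho$
have levels on axis $i$ forming an interval $I$ that starts at
$u_i=z_i$. The argument for \eqref{eq:beyond} applies to each of these
types. Hence, by \eqref{eq:exit}, the round succeeds with the pair
$(i,\rho)$ if and only if $m_i\in I$, $m_j\geq z_j$ and
$m_{j'}\geq z_{j'}$. This is again a product of intervals with smallest
element $z$.

Since $12d<\rho<3b/2$, there are at most $2\log b$ values of $\rho$. So
the final round gives at most $1+6\log b\leq7\log b$ products, and we
obtain at most $A$ products overall. They are pairwise disjoint, and
therefore their smallest elements are distinct. The lemma follows.
\end{proof}

\section{General Case}
We now give a data structure for arbitrary query points. It supports
\emph{reporting queries}, which list the points of $P$ dominated by
$q$, and \emph{lowest-point queries}, which return a lowest such point
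or state that there is none.

\subsection{Data Structure}\label{sec:ds}
We denote the data structure on $P$ by \Dom$(P)$. If $n<b^{db}$, it is
a list that is scanned by every query. Otherwise we apply the rank
reduction of Section~\ref{sec:config}, keep a search tree on each axis
for converting queries, and build the four substructures below. All
dictionaries are balanced search trees, so a lookup takes $O(\log n)$
time.

For a grid point $q$ and $m\in M$, the \emph{block} $B(q,m)$ is the set
of grid points that $q$ dominates with configuration $m$. The $b^d$
blocks of $q$ partition the region dominated by $q$. The block $B(q,m)$
is a union of at most $r^d$ cells of type $m+\one$ inside $C_q(m)$. It
is determined by $m$ and $C_q(m+\one)$, which serve as its key. For
each $m$, a point lies in at most $r^d$ blocks.

\paragraph{Nonempty Cells: {\mdseries\CellList}.}
For every type and every nonempty cell of that type, we store the list
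of its points, their number and the lowest of them. Each point lies in
$O(1)$ cells, so this takes $O(n\log n)$ time. With \CellList we can
obtain the whole profile of any grid point $x$ in $O(\log n)$ time.
After that, we can run $\Canon(E_x,m)$ for all $m\in M$ in constant
time. Indeed, each test in the procedure compares two counts, or
compares a count with a fixed rational power of $\lambda$, which can be
done with $O(\log n)$-bit integers.

\paragraph{Large Blocks: {\mdseries\LargeBlock}.}
A block is \emph{large} if it contains more than $r^d$ points of $P$.
For each large block we store the number of its points and the lowest
of them. For each $m$, at most $n/r^d$ cells of type $m$ have more than
$r^d$ points. In each of them we compute this information for all $r^d$
blocks by prefix sums and prefix minima over its subcells of type
$m+\one$. This takes $O(n\log n)$ time in total.

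Let $\est(q)$ be the number of points of $P$ in the large blocks of
$q$, and let $k(q)$ be the number of points of $P$ dominated by $q$. We
can compute $\est(q)$ in $O(\log n)$ time. Since $b^dr^d\leq K$,
\begin{equation}\label{eq:est}
\est(q)\leq k(q)\leq\est(q)+K.
\end{equation}

\paragraph{Exceptional Points: {\mdseries\ExcBlock}.}
Let $p\in P$ and $m\in M$. If some grid point dominates $p$ with
configuration $m$, there is a smallest one, which we denote by
$q(p,m)$. It is obtained by adding one to digit $m_t+1$ of each $p_t$
and setting the later digits to zero. We call $p$ \emph{exceptional} if
there is such an $m$ for which $\est(q(p,m))\leq2K$ and $\Canon(E_p,m)$
fails. This can be tested in $O(\log n)$ time per point.

In this situation $q(p,m)$ is shallow by \eqref{eq:est}, so $p$ is not
regular by Lemma~\ref{lem:exist}. By Lemma~\ref{lem:regular}, there are
$O(n/r^d)$ exceptional points. For every block containing an
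exceptional point, we store the list of its exceptional points with the
lowest one first. A point appears in $O(r^d)$ lists. Hence \ExcBlock
has size $O(n)$ and is built in $O(n\log n)$ time.

\paragraph{Canonical Cells: {\mdseries\Dom$(P_C)$}.}
For every non-exceptional point $p$ and every type $z$ returned by
$\Canon(E_p,m)$ for some $m\in M$, we put $p$ into a set $P_C$
associated with the cell $C=C_p(z)$. We build \Dom$(P_C)$ recursively
for every nonempty set $P_C$, and keep these structures in a
dictionary. Each copy of a point has a pointer to the original input
point.

Let $\beta=24d(2d+1)$. Returned types are light, and each point is put
into at most $A$ sets by Lemma~\ref{lem:few}. Therefore
\begin{equation}\label{eq:sizes}
|P_C|\leq\lambda^{12d}\leq n^{\beta/b}
\qquad\text{and}\qquad\sum_C|P_C|\leq An.
\end{equation}
The constant $\beta$ does not depend on $b$, and $A$ grows as
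$b^g\log^{g+1}b$. So, for a given $\eps>0$, we can fix $b$ such that
\begin{equation}\label{eq:b}
A\,(\beta/b)^{g+\eps}\leq1/2.
\end{equation}
In particular $\beta<b$, and the recursion terminates.

\begin{lemma}\label{lem:size}
\Dom$(P)$ can be built in $O(n\log^{g+\eps}n)$ time and space.
\end{lemma}
\begin{proof}
The work outside the recursive calls is at most $D_0\,n\log n$ for a
constant $D_0$. We show by induction that the total work is at most
$D\,n\max\{1,\log n\}^{g+\eps}$, where $D\geq2D_0$ is large enough for
the case $n<b^{db}$. For larger $n$, we have $(\beta/b)\log n\geq1$. By
\eqref{eq:sizes}, \eqref{eq:b} and $g\geq1$, the total work is at most
\[
D_0\,n\log n+An\cdot D\bigl((\beta/b)\log n\bigr)^{g+\eps}
\leq D\,n\log^{g+\eps}n.
\]
The space is bounded by the construction time.
\end{proof}

\subsection{Query Algorithm}
We first convert the query point $q$ to a grid point. For a reporting
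query, we compute $\est(q)$ and distinguish two cases.

\paragraph{Case 1: $\est(q)>K$.}
We split the blocks of $q$ into $O(r^d)$ pairwise disjoint cells, look
up each cell in \CellList, and report its points. This takes
$O(r^d\log n+k(q))$ time. Since $\log n=O(r)$ and $k(q)>r^{d+1}$, the
time is $O(k(q))$.

\paragraph{Case 2: $\est(q)\leq K$.}
Here $k(q)\leq2K$ by \eqref{eq:est}, and this is the only property of
$q$ that we use. We report the exceptional points dominated by $q$ by
looking up the blocks of $q$ in \ExcBlock.

For the other points, we run $\Canon(E_q,m)$ for all $m\in M$. Consider
each returned type $z$ together with the type $z^+$ of
Lemma~\ref{lem:few}. Let $q^z$ be obtained from $q$ by keeping the
first $z^+_t+1$ digits of each $q_t$ and setting the later digits to
zero. We query \Dom$(P_C)$ with $q^z$ for $C=C_q(z)$, if this structure
exists.

\begin{lemma}\label{lem:correct}
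If $k(q)\leq2K$, the recursive queries report every non-exceptional
point dominated by $q$ exactly once, and they report no other point.
\end{lemma}
\begin{proof}
We have $p_t<q^z_t$ if and only if $p_t<q_t$ and the common prefix of
$p_t$ and $q_t$ has length at most $z^+_t$. So a point $p$ lies in
$C_q(z)$ and is dominated by $q^z$ if and only if $q$ dominates $p$
with a configuration $m$ such that $z\leq m\leq z^+$. By
Lemma~\ref{lem:few}, these ranges of $m$ are disjoint for different
$z$. Thus only points dominated by $q$ are reported, and none is
reported twice. Exceptional points are not stored in the sets $P_C$.

Conversely, let $q$ dominate a non-exceptional point $p$ with
configuration $m$. Since $q(p,m)\leq q$, we have
$\est(q(p,m))\leq k(q)\leq2K$. As $p$ is not exceptional,
$\Canon(E_p,m)$ returns a type $z$, and $p\in P_C$ for $C=C_p(z)$. By
Observation~\ref{obs:local}, $\Canon(E_q,m)=z$ and $C=C_q(z)$. Hence
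the recursive query for $z$ reports $p$.
\end{proof}

\paragraph{Lowest-Point Queries.}
If $q$ has a large block, we find the lowest point $p^*$ over its large
blocks using \LargeBlock, keep it as a candidate, and replace $q_1$ by
$p^*_1$. Whether or not this happens, the resulting query point
dominates only points from the blocks of the original query that are
not large. There are at most $b^dr^d\leq K$ of them. We therefore
proceed as in Case~2, except that we read only the first point of each
list of \ExcBlock and make lowest-point queries in the recursion. By
Lemma~\ref{lem:correct}, the lowest candidate is the answer.

\paragraph{Analysis of the Running Time.}
A call takes $O(\log n)$ time, plus constant time for each point that
it reports itself. It makes at most $A$ recursive calls, each on a set
of at most $n^{\beta/b}$ points. No point is reported twice. Hence the
query time is $T(n)+O(k)$, where $T(n)$ bounds the remaining cost on
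sets of at most $n$ points and satisfies
\[
T(n)\leq O(\log n)+A\cdot T(n^{\beta/b}).
\]
By \eqref{eq:b}, the induction in Lemma~\ref{lem:size} gives
$T(n)=O(\log^{g+\eps}n)$. Recalling that $g=\lfloor d/2\rfloor-1$ for
both even and odd $d$, we arrive at our main result.

\begin{theorem}\label{thm:main}
Let $d\geq4$ and $\eps>0$ be constants. For a set $P$ of $n$ points in
$\R^d$, a data structure can be built deterministically in
$O(n\log^{\lfloor d/2\rfloor-1+\eps}n)$ time and space that reports the
$k$ points of $P$ dominated by a query point in
$O(\log^{\lfloor d/2\rfloor-1+\eps}n+k)$ time. It also finds a lowest
such point, or decides that there is none, in
$O(\log^{\lfloor d/2\rfloor-1+\eps}n)$ time.
\end{theorem}

The data structure consists of lists and search trees. By Chazelle's
lower bound quoted in the introduction, no pointer machine structure
with query time $O(\log^{O(1)}n+k)$ has a space exponent smaller than
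$\lfloor d/2\rfloor-1$.

The theorem also holds for non-strict dominance: in the first rank
reduction, we count the input coordinates that are at most the query
coordinate.

\begin{corollary}
For constants $d\geq4$ and $\eps>0$, the maxima of $n$ points in $\R^d$
can be computed deterministically in
$O(n\log^{\lfloor d/2\rfloor-1+\eps}n)$ time, and all $k$ dominance
pairs can be reported in $O(n\log^{\lfloor d/2\rfloor-1+\eps}n+k)$
time.
\end{corollary}
\begin{proof}
Negate all coordinates, build the data structure, and query it with
every point. A point is a maximum if and only if its lowest-point query
finds nothing. Reporting queries give the pairs. If maxima are defined
by non-strict inequalities between distinct points, we first replace
the coordinates by ranks, breaking ties by the lexicographic order of
the points. This turns that relation into strict dominance.
\end{proof}

\begin{corollary}
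Let $d\geq3$ and $\eps>0$ be constants.
\begin{itemize}
\item[(a)] Among $n$ axis-parallel boxes in $\R^d$, the $k$ pairs in
which one box contains the other can be reported in
$O(n\log^{d-1+\eps}n+k)$ time.
\item[(b)] A set of $n$ points in $\R^d$ can be preprocessed in
$O(n\log^{\lceil d/2\rceil-1+\eps}n)$ time so that an exact $L_1$
nearest neighbor of a query point can be found in
$O(\log^{\lceil d/2\rceil-1+\eps}n)$ time.
\end{itemize}
\end{corollary}
\begin{proof}
For (a), map the box with smallest corner $x$ and largest corner $y$ to
$(-x,y)\in\R^{2d}$. Containment becomes non-strict dominance. For (b),
fix $\sigma\in\{-1,1\}^d$ and map each point $p$ to
$(-\sum_t\sigma_tp_t,\ \sigma_1p_1,\ldots,\sigma_dp_d)\in\R^{d+1}$. A
non-strict lowest-point query with
$(\infty,\sigma_1q_1,\ldots,\sigma_dq_d)$ returns a nearest neighbor of
$q$ within one closed orthant with apex $q$. We take the best answer
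over the $2^d$ choices of $\sigma$.
\end{proof}

\end{document}
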